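\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prob}{Problem}[section]
\newtheorem*{oip}{The Optimal Isolation Problem}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\DeclareMathOperator{\tr}{tr}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\av}{\mathbb{E}}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal isolation theorem for Yang--Mills fields]{The optimal isolation theorem for Yang--Mills fields on spheres and its application}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Yang--Mills connection over the unit sphere $\Sn$, $n\geq5$, whose curvature satisfies $|F|^2\leq\frac{n(n-1)}{2}$ is either flat or induced by the Levi-Civita connection. The structure group is an arbitrary compact Lie group. The constant is attained by the tangent bundle, and it is twice the one in the isolation theorem of Bourguignon and Lawson. As an application, we obtain the optimal gap for the $L^p$-norm of the curvature when $p\geq\max\{n,11\}$, and for the conformally invariant $L^{n/2}$-norm when $n\geq40$.
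\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $G$ be a compact Lie group with Lie algebra $\g$. We fix an invariant inner product on $\g$ such that
\begin{equation}\label{norm}
|[A,B]|\leq\sqrt2\,|A|\,|B|\qquad\mbox{for all }A,B\in\g.
\end{equation}
For $\g\subset\so(m)$, the inner product $\langle A,B\rangle=-\frac12\tr(AB)$ has this property \cite{BL}, and it is the one we use for Riemannian vector bundles. A connection on a principal $G$-bundle is a Yang--Mills connection if its curvature $F$ is divergence free, and $F$ is then called a Yang--Mills field. We write
$$S=|F|^2=\sum_{i<j}|F(e_i,e_j)|^2,\qquad N=\frac{n(n-1)}{2},$$
where $\{e_i\}$ is an orthonormal frame of the $n$-dimensional base.

In 1979, Bourguignon, Lawson and Simons \cite{BLS} announced that Simons' gap theorem for minimal submanifolds \cite{S} has a counterpart in gauge theory. The proof appeared in \cite{BL}.

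\begin{theorem}\label{thmA}
Let $F$ be a Yang--Mills field over the unit sphere $\Sn$, $n\geq3$, with $|F|^2\leq\frac N2$. If $n\geq5$, then $F\equiv0$. If $n=3$ or $4$, then $F$ is parallel.
\end{theorem}

For $n=3,4$, spinor bundles attain the bound in Theorem \ref{thmA}. For $n\geq5$ it is not attained, while the Levi-Civita connection of $\Sn$ is a Yang--Mills connection with $|F|^2\equiv N$. So Theorem \ref{thmA} leaves the following question open.

\begin{oip}
For $n\geq5$, find the largest constant $c(n)$ such that every Yang--Mills field over $\Sn$ with $|F|^2<c(n)$ vanishes, whatever the structure group. Determine the fields with $\max|F|^2=c(n)$.
\end{oip}

Theorem \ref{thmA} has been extended to other base manifolds and to integral norms, see \cite{F,Ger,GKS,MO,Shen}. We are not aware of any dimension $n\geq5$ in which $c(n)$ has been determined.

The theory of minimal submanifolds offers a way to go beyond the range of a single Bochner formula. It originates with Peng and Terng \cite{PT}, and was developed by Ding and Xin \cite{DX}. In 2016, H. W. Xu and Z. Y. Xu \cite{XX} used it to prove the following result.

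\begin{theorem}\label{thmB}
A compact minimal hypersurface in $\mathbb{S}^{n+1}$ whose second fundamental form satisfies $n\leq|A|^2\leq n+\frac{n}{22}$ is a Clifford torus.
\end{theorem}

The main point of that method is an integral formula which comes from the Ricci identity. It converts a quartic polynomial in $A$, vanishing on the models, into terms quadratic in $\nabla A$. These terms are then absorbed with the help of Simons' formula and of Young's inequality with free parameters. In 2026, identities of this kind were applied to the first gap in higher codimension \cite{Lei,LZ,XZ}. Ge, Jia and Li \cite{GJL} reached the optimal constant for that problem, by means of polynomial weights and sums of squares found by computer.

In this paper we carry the method of Theorem \ref{thmB} over to gauge theory and solve the Optimal Isolation Problem in every dimension. The Levi-Civita connection lifts to the spin frame bundle $\mathrm{Spin}(n+1)\to\Sn$. We call a connection \emph{standard} if it is isomorphic to the one induced from this lift by a homomorphism $\rho:\mathrm{Spin}(n)\to G$ whose differential $\so(n)\to\g$ is isometric. A standard connection has parallel curvature, so it is a Yang--Mills connection, and it satisfies $|F|^2\equiv N$.

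\begin{thm}\label{mthm1}
Let $F$ be a Yang--Mills field over the unit sphere $\Sn$, $n\geq5$. Then
\begin{equation}\label{simons}
\int_{\Sn}|F|^4\Big(|F|^2-\frac{n(n-1)}{2}\Big)\geq0,
\end{equation}
with equality if and only if the connection is flat or standard. In particular, if $|F|^2\leq\frac{n(n-1)}{2}$, then the connection is flat or standard.

Up to a trivial flat summand, the standard Riemannian vector bundles are the tangent bundle of $\Sn$ and, for $5\leq n\leq8$, the real spinor bundles of rank $8$.
\end{thm}

Thus $c(n)=\frac{n(n-1)}2$. The proof has two steps. First we average the cubic term of the Bochner formula over all oriented $4$-planes. This gives an estimate which is sharp on the standard connections, and whose error involves only the trace-free stress-energy tensor and the Chern--Weil form $\langle F\wedge F\rangle$. Then we remove the error by two integral formulas of Peng--Terng type.

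We also consider integral norms of the curvature. Gerhardt \cite{Ger} showed that the $L^{n/2}$-norms of nonzero Yang--Mills fields over $\Sn$ are bounded away from zero; see also Feehan \cite{F}. In dimension four, Gursky, Kelleher and Streets \cite{GKS} obtained a sharp gap theorem by combining the Bochner formula with the Yamabe invariant. In Section \ref{sec3} we use the sharp Sobolev inequality in a similar way. Let $d\mu$ be the volume measure of $\Sn$, normalized to have total mass one.

\begin{thm}\label{mthm2}
Let $F$ be a Yang--Mills field over the unit sphere $\Sn$. Suppose that either

{\rm (i)} $n\geq5$ and $p\geq\max\{n,11\}$, or

{\rm (ii)} $n\geq40$ and $p\geq\frac n2$.

\noindent If $\big(\int_{\Sn}|F|^pd\mu\big)^{2/p}\leq\frac{n(n-1)}{2}$, then the connection is flat or standard.
\end{thm}

\section{Yang--Mills fields over the unit sphere}\label{sec2}

Let $F$ be a Yang--Mills field over $\Sn$, $n\geq5$. Unless stated otherwise, Latin indices run from $1$ to $n$, and integrals are taken over $\Sn$ with respect to $d\mu$. Let $\{e_i\}$ be a local orthonormal frame with dual frame $\{e^i\}$, and let $\iota_k$ be the interior product with $e_k$. Exterior forms are normed so that the monomials $e^{i_1}\wedge\dots\wedge e^{i_r}$, $i_1<\dots<i_r$, are orthonormal. An upper index $\alpha$ denotes a component in an orthonormal basis of a fibre of the adjoint bundle, and we identify such a fibre with $\g$.

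Put $F_{ij}=F(e_i,e_j)$ and $T_{kij}=(\nabla_{e_k}F)(e_i,e_j)$, so that
$$|\nabla F|^2=\sum_k\sum_{i<j}|T_{kij}|^2.$$
The Bianchi identity and the Yang--Mills equation read
\begin{equation}\label{bianchi}
T_{kij}+T_{ijk}+T_{jki}=0,\qquad\sum_kT_{kkj}=0.
\end{equation}
Together with the Ricci identity, they give (see \cite{BL})
$$\sum_k\nabla_k\nabla_kF_{ij}=2(n-2)F_{ij}-2\sum_k[F_{ik},F_{kj}].$$
Hence
\begin{equation}\label{bochner}
\frac12\Delta S=|\nabla F|^2+2(n-2)S-C,
\end{equation}
where $C=\sum_{i,j,k}C_{ijk}$ and $C_{ijk}=\langle[F_{ij},F_{jk}],F_{ik}\rangle$. Multiplying (\ref{bochner}) by $S$ and integrating, we get
\begin{equation}\label{weighted}
\int\Big(S|\nabla F|^2+\frac12|\nabla S|^2\Big)=\int S\big[C-2(n-2)S\big].
\end{equation}

We shall work with the gauge invariant tensors
$$P_{ij}=\sum_k\langle F_{ik},F_{jk}\rangle,\qquad \mathring P_{ij}=P_{ij}-\frac{2S}{n}\delta_{ij},\qquad\Theta=\sum_\alpha F^\alpha\wedge F^\alpha.$$
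By (\ref{bianchi}), they satisfy the familiar conservation laws
\begin{equation}\label{conserv}
\sum_i\nabla_iP_{ij}=\frac12\nabla_jS,\qquad d\Theta=0.
\end{equation}
The quartic polynomial which measures the deviation from the models is
\begin{equation}\label{defV}
V=\frac{n-4}{n^2-4}|\mathring P|^2+\frac{1}{3(n-3)}|\Theta|^2.
\end{equation}

Our first lemma is purely algebraic.

\begin{lemma}\label{cubic}
At every point and for every $\lambda>0$,
$$C\leq(n-2)S\Big(\lambda+\frac{S}{N\lambda}\Big)+\frac V\lambda.$$
\end{lemma}

\begin{proof}
Let $E_{ij}$ be the endomorphism $v\mapsto\langle e_j,v\rangle e_i-\langle e_i,v\rangle e_j$. The $E_{ij}$, $i<j$, form an orthonormal basis of $\so(n)$, and $[E_{ij},E_{jk}]=E_{ik}$ for distinct $i,j,k$. We regard $F$ as the linear map $\so(n)\to\g$ with $F(E_{ij})=F_{ij}$. It does not depend on the frame. Let
$$\Gamma(x,y)=\langle F(x),F(y)\rangle$$
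be its Gram form. To each orthonormal frame we attach the orthonormal triple
$$x_1=\frac{E_{12}+E_{34}}{\sqrt2},\qquad x_2=\frac{E_{23}+E_{14}}{\sqrt2},\qquad x_3=\frac{E_{13}-E_{24}}{\sqrt2}.$$
It spans the self-dual $2$-vectors of the $4$-plane spanned by $e_1,\dots,e_4$. We write $\av$ for the mean over all orthonormal frames, with respect to the Haar measure of $O(n)$.

The expansion of $2\sqrt2\,\langle[F(x_1),F(x_2)],F(x_3)\rangle$ has eight terms. Four of them are $C_{123}$, $C_{214}$, $C_{234}$ and $C_{341}$, each of which has mean $\frac{C}{n(n-1)(n-2)}$. The other four change sign when $e_1$ is replaced by $-e_1$, so they have mean zero. Therefore
\begin{equation}\label{mean}
C=\sqrt2\,(n-2)N\;\av\,\langle[F(x_1),F(x_2)],F(x_3)\rangle.
\end{equation}

Let $H$ be the positive semidefinite $3\times3$ matrix $(\Gamma(x_a,x_b))$, and let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric functions of its eigenvalues. The trilinear form $\langle[\cdot,\cdot],\cdot\rangle$ on $\g$ is alternating. So (\ref{norm}) and the Gram--Schmidt process give
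$$\langle[F(x_1),F(x_2)],F(x_3)\rangle\leq\sqrt{2\sigma_3}.$$
From $9\sigma_3\leq\sigma_1\sigma_2$ and Young's inequality, we have
$$\sqrt{\sigma_3}\leq\frac16\Big(\lambda\sigma_1+\frac{\sigma_2}{\lambda}\Big).$$
Write $H=U\cdot I+\mathring H$ with $\tr\mathring H=0$. Then $\sigma_1=3U$ and $\sigma_2=3U^2-\frac12|\mathring H|^2$. Thus (\ref{mean}) yields
\begin{equation}\label{mean2}
C\leq(n-2)N\Big[\lambda\,\av U+\frac1\lambda\,\av\Big(U^2-\frac16|\mathring H|^2\Big)\Big].
\end{equation}

To compute these means, recall that the space of symmetric bilinear forms on $\so(n)$, $n\geq5$, is the orthogonal sum of four inequivalent irreducible $O(n)$-modules. They are the scalar, the trace-free Ricci and the Weyl curvature tensors, and the $4$-forms \cite[Chapter 1]{Besse}. The Ricci contraction of $\Gamma$ is $P$, so the trace-free Ricci component of $\Gamma$ takes the value $(\mathring P_{ii}+\mathring P_{jj})/(n-2)$ on $(E_{ij},E_{ij})$. Let $W$ be the Weyl component of $\Gamma$. Since
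$$U=\frac16\sum_{1\leq i<j\leq4}|F_{ij}|^2+\frac16\Theta_{1234},$$
the four components of $\Gamma$ contribute to $U$ as follows:
\begin{equation}\label{split}
U=\frac SN+\frac{1}{2(n-2)}\sum_{i=1}^4\mathring P_{ii}+\frac13\sum_{a=1}^3W(x_a,x_a)+\frac16\Theta_{1234}.
\end{equation}
By Schur's lemma, these four functions on $O(n)$ are mutually orthogonal in $L^2$. In particular $\av U=S/N$. Schur's lemma also shows that, for $u,v$ in an irreducible orthogonal module of dimension $d$, the mean of $\langle u,gv\rangle^2$ over $g\in O(n)$ is $|u|^2|v|^2/d$.

The trace-free part of the orthogonal projection onto a $4$-plane has squared norm $4(n-4)/n$, and the trace-free symmetric matrices form a space of dimension $(n-1)(n+2)/2$. Hence
\begin{equation}\label{var1}
\av\Big(\sum_{i=1}^4\mathring P_{ii}\Big)^2=\frac{8(n-4)}{n(n-1)(n+2)}|\mathring P|^2,\qquad\av\,\Theta_{1234}^2=\binom n4^{-1}|\Theta|^2.
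\end{equation}
Let $d$ now be the dimension of the Weyl module, which we equip with the Hilbert--Schmidt norm. The tensor $\frac13\sum_ax_a\otimes x_a$ has squared norm $\frac13$, so its Weyl component has squared norm at most $\frac13$. The trace-free symmetric forms on the span of $x_1,x_2,x_3$ are the self-dual Weyl tensors of the $4$-plane. Extended by zero, they form a five-dimensional subspace of the Weyl module of $\mathbb{R}^n$. It follows that
\begin{equation}\label{var2}
\av\Big(\frac13\sum_{a=1}^3W(x_a,x_a)\Big)^2\leq\frac{|W|^2}{3d},\qquad\av|\mathring H|^2=\frac{5|W|^2}{d}.
\end{equation}
As $\frac13<\frac56$, the total contribution of $W$ to (\ref{mean2}) is nonpositive. From (\ref{split}), (\ref{var1}) and (\ref{var2}), we obtain
\begin{eqnarray*}
\av\Big(U^2-\frac16|\mathring H|^2\Big)&\leq&\frac{S^2}{N^2}+\frac{2(n-4)|\mathring P|^2}{n(n-1)(n+2)(n-2)^2}+\frac{|\Theta|^2}{36\binom n4}\\
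&=&\frac{S^2}{N^2}+\frac{V}{(n-2)N}.
\end{eqnarray*}
Inserting this into (\ref{mean2}) proves the lemma.
\end{proof}

Next we bound the derivative terms which the Ricci identity will produce.

\begin{lemma}\label{deriv}
At every point,
\begin{equation}\label{dP}
-\sum_{i,j,k}\nabla_kP_{ij}\nabla_jP_{ik}\leq\frac43S|\nabla F|^2,
\end{equation}
\begin{equation}\label{dTheta}
|\delta\Theta|^2\leq\frac{8(n-3)}{n-1}S|\nabla F|^2.
\end{equation}
\end{lemma}

\begin{proof}
We reduce both estimates to real-valued tensors. Let $\omega$ be a real $2$-form. Let $t=(t_{kij})$ be a real tensor which is skew in $i,j$ and satisfies (\ref{bianchi}). We view $t$ as a family of $2$-forms $t_k$ and put $|t|^2=\sum_k|t_k|^2$. If a bilinear map $B$ satisfies $|B(\omega,t)|\leq c|\omega||t|$ for all such $\omega$ and $t$, then
\begin{equation}\label{reduce}
\Big|\sum_\alpha B(F^\alpha,T^\alpha)\Big|\leq c\sum_\alpha|F^\alpha||T^\alpha|\leq c\,|F|\,|\nabla F|.
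\end{equation}
In what follows we assume $|\omega|=1$ and choose the frame so that
$$\omega=\sum_{r=1}^{[n/2]}\lambda_r\,e^{2r-1}\wedge e^{2r},\qquad\sum_r\lambda_r^2=1.$$
Let $K$ be the skew-symmetric endomorphism with $Ke_i=\sum_a\omega_{ia}e_a$.

\medskip
\noindent\emph{Proof of} (\ref{dP}). For a tensor $X_{kij}$ symmetric in $i,j$, put
$$X'_{kij}=\frac13(X_{kij}+X_{ijk}+X_{jki}),\qquad X''=X-X',\qquad|X|^2=\sum_{i,j,k}X_{kij}^2.$$
Then $X'$ is the totally symmetric part of $X$, and
\begin{equation}\label{hook}
\sum_{i,j,k}X_{kij}X_{jik}=\frac32|X'|^2-\frac12|X|^2=|X'|^2-\frac12|X''|^2.
\end{equation}
We have $\nabla P=\sum_\alpha X(F^\alpha,T^\alpha)$, where
$$X(\omega,t)_{kij}=t(e_k,e_j,Ke_i)+t(e_k,e_i,Ke_j).$$
By (\ref{reduce}) and (\ref{hook}), it suffices to show that $X=X(\omega,t)$ satisfies $|X''|^2\leq\frac83|t|^2$.

Extend the tensors complex multilinearly and take components in a unitary basis $\{v_a\}$ with $Kv_a=\sqrt{-1}\,\mu_av_a$. Here $\mu_a\in[-1,1]$, and the sum of the squared moduli of the components of a tensor is the same as in the real frame. We find
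$$X_{abc}=\sqrt{-1}\,(\mu_c-\mu_b)\,t_{abc}.$$
Fix $a,b,c$. Let $\Pi$ be the orthogonal projection of $\mathbb{C}^3$ onto the plane of vectors with coordinate sum zero, and let
$$D=\mathrm{diag}(\mu_c-\mu_b,\ \mu_a-\mu_c,\ \mu_b-\mu_a).$$
By (\ref{bianchi}), the vector $z=(t_{abc},t_{bca},t_{cab})$ lies in this plane, and
$$(X''_{abc},X''_{bca},X''_{cab})=\sqrt{-1}\,\Pi D\Pi z.$$
Since $\tr D=0$, we have $\tr(\Pi D\Pi)=0$ and $\tr\big((\Pi D\Pi)^2\big)=\frac13\tr(D^2)$. So the eigenvalues of $\Pi D\Pi$ on the plane are $\pm\sqrt{\tr(D^2)/6}$. Moreover $\tr(D^2)\leq8$, because $\mu_a,\mu_b,\mu_c\in[-1,1]$. Summing over $a,b,c$, we get
$$|X''|^2\leq\frac43\sum_{a,b,c}|t_{abc}|^2=\frac83|t|^2.$$

\medskip
\noindent\emph{Proof of} (\ref{dTheta}). The Yang--Mills equation gives
$$\delta\Theta=-2\sum_\alpha\eta(F^\alpha,T^\alpha),\qquad\eta(\omega,t)=\sum_k\iota_k\omega\wedge t_k.$$
Put $\beta=\frac4{n-1}\in(0,1]$. By (\ref{reduce}), it suffices to show that $|\eta(\omega,t)|^2\leq(2-\beta)|t|^2$.

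Let $\varphi$ be a $3$-form, and put $s_k=\iota_{Ke_k}\varphi$ and $\xi=\sum_k\iota_ks_k$. Since $\sum_k\iota_kt_k=0$, we have
$$\langle\eta(\omega,t),\varphi\rangle=\sum_k\langle t_k,s_k\rangle=\sum_k\Big\langle t_k,\ s_k-\frac{e^k\wedge\xi}{n-1}\Big\rangle.$$
By the Cauchy--Schwarz inequality, it remains to prove that
\begin{equation}\label{dual}
\sum_k\Big|s_k-\frac{e^k\wedge\xi}{n-1}\Big|^2=\sum_k|s_k|^2-\frac{|\xi|^2}{n-1}\leq(2-\beta)|\varphi|^2.
\end{equation}
Set $\ell_{2r-1}=\ell_{2r}=\lambda_r^2$, and $\ell_n=0$ if $n$ is odd. Set $y_{cr}=\varphi(e_{2r-1},e_{2r},e_c)$. Then
$$\sum_k|s_k|^2=\sum_{a<b<c}(\ell_a+\ell_b+\ell_c)\varphi_{abc}^2,\qquad\xi_c=-2\sum_r\lambda_ry_{cr}.$$
If $\{a,b,c\}$ contains no pair $\{2r-1,2r\}$, then $\varphi_{abc}$ does not occur in $\xi$, and $\ell_a+\ell_b+\ell_c\leq1\leq2-\beta$. Every other triple has the form $\{2r-1,2r,c\}$ for a unique pair $(c,r)$.

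Fix $c$, and let $r$ run over the indices with $c\notin\{2r-1,2r\}$, so that $\sum_r\lambda_r^2=1-\ell_c$. For real numbers $z_r$ and $0\leq\beta\leq1$, expanding the squares shows that
$$2\sum_rz_r^2-\beta\Big(\sum_rz_r\Big)^2\leq(2-\beta)\Big(\sum_r|z_r|\Big)^2.$$
We apply this to $z_r=\lambda_ry_{cr}$. The triples $\{2r-1,2r,c\}$ contribute to the left side of (\ref{dual}) the amount
\begin{eqnarray*}
& &\ell_c\sum_ry_{cr}^2+2\sum_r\lambda_r^2y_{cr}^2-\beta\Big(\sum_r\lambda_ry_{cr}\Big)^2\\
&\leq&\big[\ell_c+(2-\beta)(1-\ell_c)\big]\sum_ry_{cr}^2\ \leq\ (2-\beta)\sum_ry_{cr}^2.
\end{eqnarray*}
Summing over $c$ gives (\ref{dual}).
\end{proof}

The following lemma takes the place of the Peng--Terng integral formula.

\begin{lemma}\label{PTlemma}
We have
$$N\int V\leq(1-\epsilon_n)\int S|\nabla F|^2+\frac18\int|\nabla S|^2,$$
where
$$\epsilon_n=\frac{7n^2-46n+60}{3(n-3)(n^2-4)}>0\qquad\mbox{for }n\geq5.$$
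\end{lemma}

\begin{proof}
On the unit sphere, the Ricci identity gives
$$\sum_j(\nabla_j\nabla_k-\nabla_k\nabla_j)P_{ij}=n\mathring P_{ik}.$$
We pair this with $P_{ik}$ and integrate by parts, as in Berger and Ebin \cite{BE}. Using (\ref{conserv}) and (\ref{dP}), we get
\begin{eqnarray}\label{intP}
n\int|\mathring P|^2&=&\nonumber\int\Big(\frac14|\nabla S|^2-\sum_{i,j,k}\nabla_kP_{ij}\nabla_jP_{ik}\Big)\\
&\leq&\int\Big(\frac14|\nabla S|^2+\frac43S|\nabla F|^2\Big).
\end{eqnarray}

For the closed $4$-form $\Theta$, the Weitzenb\"ock formula gives
$$4(n-4)\int|\Theta|^2=\int\big(|\delta\Theta|^2-|\nabla\Theta|^2\big).$$
Each component of $\delta\Theta$ is a signed sum of $n-3$ components of $\nabla\Theta$, and no component of $\nabla\Theta$ is used twice. So $|\delta\Theta|^2\leq(n-3)|\nabla\Theta|^2$, as in Gallot and Meyer \cite{GM}. Together with (\ref{dTheta}), this yields
\begin{equation}\label{intTheta}
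\int|\Theta|^2\leq\frac{1}{4(n-3)}\int|\delta\Theta|^2\leq\frac2{n-1}\int S|\nabla F|^2.
\end{equation}

Put $\gamma_n=\frac{(n-1)(n-4)}{n^2-4}<1$. It follows from (\ref{defV}), (\ref{intP}) and (\ref{intTheta}) that
$$N\int V\leq\Big(\frac{2\gamma_n}{3}+\frac{n}{3(n-3)}\Big)\int S|\nabla F|^2+\frac{\gamma_n}{8}\int|\nabla S|^2.$$
The first coefficient equals $1-\epsilon_n$. Finally,
$$7n^2-46n+60=7(n-5)^2+24(n-5)+5>0.\qedhere$$
\end{proof}

We can now prove the isolation theorem.

\begin{proof}[Proof of Theorem \ref{mthm1}]
At a point where $S>0$, we take $\lambda=S/N$ in Lemma \ref{cubic} and multiply by $S$. This gives
\begin{equation}\label{point}
S\big[C-2(n-2)S\big]\leq(n-2)S^2\Big(\frac SN-1\Big)+NV,
\end{equation}
which also holds where $S=0$. Substituting (\ref{point}) into (\ref{weighted}) and applying Lemma \ref{PTlemma}, we obtain
\begin{equation}\label{master}
\epsilon_n\int S|\nabla F|^2+\frac38\int|\nabla S|^2\leq(n-2)\int S^2\Big(\frac SN-1\Big).
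\end{equation}
This proves (\ref{simons}). Flat and standard connections give equality, and the condition $S\leq N$ forces equality.

Suppose that equality holds in (\ref{simons}) and that the connection is not flat. By (\ref{master}), $S$ is constant. Hence $S\equiv N$ and $\nabla F=0$. The Ricci identity for $F$ then says that
$$[F(E_{kl}),F(x)]=F([E_{kl},x])\qquad\mbox{for all }x\in\so(n).$$
So $F:\so(n)\to\g$ is a homomorphism of Lie algebras at each point. As $\so(n)$ is simple, the invariant form $\Gamma$ is a multiple of the inner product. Its trace is $N$, so $F$ is isometric.

Consider the fibre product of the spin frame bundle and the given $G$-bundle, with the product connection, and fix a point in it. At this point $F=d\rho$ for a homomorphism $\rho:\mathrm{Spin}(n)\to G$. Since $F$ is parallel, $F=d\rho$ on the whole holonomy bundle through this point. The values of the curvature form on the holonomy bundle therefore span the graph of $d\rho$. The sphere is simply connected, so the Ambrose--Singer theorem shows that the holonomy group is the graph of $\rho$. Thus the holonomy bundle projects isomorphically onto the spin frame bundle. It defines a $\rho$-equivariant map from that bundle to the $G$-bundle which preserves the connections. Hence the connection is standard.

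It remains to list the real orthogonal representations $\rho$ of $\mathrm{Spin}(n)$ with $|d\rho(E_{12})|=1$. This condition says that the squares of the first coordinates of the weights of $\rho\otimes\mathbb{C}$, counted with multiplicity, add up to $2$.

Consider a nontrivial irreducible summand of $\rho\otimes\mathbb{C}$ with integral weights. If its highest weight has two nonzero coordinates, then the Weyl orbit of this weight contributes at least $4$. If its highest weight is $(k,0,\dots,0)$, then it contributes at least $2k^2$. So the summand is the vector representation, which contributes $2$.

An irreducible summand with half-integral weights contributes at least a quarter of its dimension. So it has dimension at most $8$, and it is a spin or half-spin representation with $n\leq8$. It contributes $2$ if $n=7,8$, and $1$ if $n=5,6$. In the latter case there are exactly two such summands, and they are conjugate because $\rho$ is real. In all these cases, the nontrivial part of $\rho$ is a real spin representation of dimension $8$.
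\end{proof}

\begin{rmk}
On a minimal hypersurface of a sphere, the analogue of $P$ is $A^2$. The analogue of the equality in (\ref{intP}) differs from the Peng--Terng formula for $\int\big(|A|^2\tr A^4-(\tr A^3)^2-|A|^4\big)$, used in \cite{DX,PT,XX}, only by the identity $\int\Delta\tr A^4=0$.
\end{rmk}

\section{Integral pinching for Yang--Mills fields}\label{sec3}

We keep the notation of Section \ref{sec2}. The sharp Sobolev inequality on the unit sphere \cite{Bec,BVV} states that, for $2<q\leq\frac{2n}{n-2}$ and every smooth function $\phi$,
$$\Big(\int|\phi|^q\Big)^{2/q}-\int\phi^2\leq\frac{q-2}{n}\int|\nabla\phi|^2.$$
Let $r\geq\frac n2$, and let $w\geq0$ be a continuous function with $\int w^r\leq1$. Taking $q=\frac{2r}{r-1}$ and $\phi=S$, and using H\"older's inequality, we get
\begin{equation}\label{sob}
\int(w-1)S^2\leq\frac{2}{n(r-1)}\int|\nabla S|^2.
\end{equation}

To reach the exponent $\frac n2$, we modify (\ref{master}) where the curvature is large. There we use the estimate behind Theorem \ref{thmA}. The symmetric matrix $B=(|F_{ij}|)$ is trace-free, so Okumura's inequality \cite{O} gives $\tr B^3\leq\frac{n-2}{\sqrt{n(n-1)}}(\tr B^2)^{3/2}$. Put $y=\sqrt{S/N}$. Since $\tr B^2=2S$, it follows from (\ref{norm}) that
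\begin{equation}\label{crude}
C\leq\sqrt2\,\tr B^3\leq2\sqrt2\,(n-2)Sy.
\end{equation}
Let $y_0=1+\sqrt2$, and define a continuous function by
$$v(y)=\left\{\begin{array}{ll}y^2-1,&0\leq y\leq y_0,\\ 2\sqrt2\,y-2,&y\geq y_0.\end{array}\right.$$
We apply (\ref{point}) where $y\leq y_0$, and we apply (\ref{crude}) and $V\geq0$ elsewhere. This gives
$$S\big[C-2(n-2)S\big]\leq(n-2)S^2v(y)+NV.$$
By (\ref{weighted}) and Lemma \ref{PTlemma}, we have
\begin{equation}\label{master2}
\epsilon_n\int S|\nabla F|^2+\frac38\int|\nabla S|^2\leq(n-2)\int S^2v(y).
\end{equation}

\begin{lemma}\label{calc}
For all real $m\geq20$ and $y\geq0$,
$$\Big(1+\frac4{15}v(y)\Big)^m\leq\frac7{15}+\frac8{15}y^m.$$
\end{lemma}

\begin{proof}
The power mean $(\frac7{15}+\frac8{15}y^m)^{1/m}$ is nondecreasing in $m$, so we may take $m=20$. For $y\geq y_0$, we have
$$1+\frac4{15}v(y)\leq\Big(\frac{7}{15y_0}+\frac{8\sqrt2}{15}\Big)y=\Big(\sqrt2-\frac7{15}\Big)y<0.95\,y.$$
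Since $0.95^{20}<e^{-1}<\frac8{15}$, the claim holds in this range.

For $y\leq y_0$, we must show that
$$h(z)=\frac7{15}+\frac8{15}z^{10}-\Big(\frac{11+4z}{15}\Big)^{20}$$
is nonnegative on $[0,y_0^2]$. We know that $h(1)=0$ and $h(y_0^2)>0$. The sign of $h'(e^t)$ is that of
$$g(t)=9t-19\log\frac{11+4e^t}{15}.$$
The function $g$ is concave, $g(0)=0$, and $g'(0)=9-\frac{76}{15}>0$. Hence $h$ decreases on $[0,1]$, while on $[1,\infty)$ it first increases and then decreases. Therefore $h\geq0$ on $[0,y_0^2]$.
\end{proof}

We now turn to the integral isolation theorem.

\begin{proof}[Proof of Theorem \ref{mthm2}]
The hypothesis says that $\int y^p\leq1$.

Case (i). We take $w=y^2=S/N$ and $r=\frac p2\geq\frac n2$ in (\ref{sob}). Then
$$(n-2)\int S^2\Big(\frac SN-1\Big)\leq\frac{4(n-2)}{n(p-2)}\int|\nabla S|^2.$$
Since $p\geq n$ and $p\geq11$, we have
$$\frac{4(n-2)}{n(p-2)}\leq\frac4p\leq\frac4{11}<\frac38.$$
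So (\ref{master}) gives $\int S|\nabla F|^2=0$.

Case (ii). By H\"older's inequality, $\int y^{n/2}\leq1$. We take $w=1+\frac4{15}v(y)>0$ and $r=\frac n2\geq20$. Lemma \ref{calc} shows that $\int w^r\leq1$. By (\ref{sob}),
$$(n-2)\int S^2v(y)\leq\frac{15}{n}\int|\nabla S|^2\leq\frac38\int|\nabla S|^2.$$
So (\ref{master2}) gives $\int S|\nabla F|^2=0$.

In both cases, the inequality $|\nabla S|^2\leq4S|\nabla F|^2$ shows that $S$ is constant. The hypothesis now means that $S\leq N$. By Theorem \ref{mthm1}, the connection is flat or standard.
\end{proof}

We close with two questions that the argument above does not answer. The bundle $T\Sn\oplus T\Sn$ has $|F|^2\equiv2N$, which suggests an analogue of the second pinching problem for minimal hypersurfaces.

\begin{prob}
Let $F$ be a Yang--Mills field over $\Sn$, $n\geq5$, with $N\leq|F|^2\leq2N$. Must $F$ be parallel?
\end{prob}

Theorem \ref{mthm2} does not cover the $L^{n/2}$-norm for $5\leq n\leq39$, and it does not cover the Yang--Mills energy in any dimension.

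\begin{prob}
For which $n\geq5$ and $p\geq2$ does the Levi-Civita connection minimize $\int|F|^p$ among all smooth non-flat Yang--Mills connections over $\Sn$?
\end{prob}

\begin{thebibliography}{99}

\bibitem{Bec} W. Beckner, Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality, \emph{Ann. of Math.}, {\bf 138}(1993), 213--242.

\bibitem{BE} M. Berger and D. Ebin, Some decompositions of the space of symmetric tensors on a Riemannian manifold, \emph{J. Differ. Geom.}, {\bf 3}(1969), 379--392.

\bibitem{Besse} A. L. Besse, \emph{Einstein Manifolds}, Springer-Verlag, Berlin, 1987.

\bibitem{BVV} M.-F. Bidaut-V\'eron and L. V\'eron, Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations, \emph{Invent. Math.}, {\bf 106}(1991), 489--539.

\bibitem{BL} J.-P. Bourguignon and H. B. Lawson, Stability and isolation phenomena for Yang--Mills fields, \emph{Comm. Math. Phys.}, {\bf 79}(1981), 189--230.

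\bibitem{BLS} J.-P. Bourguignon, H. B. Lawson and J. Simons, Stability and gap phenomena for Yang--Mills fields, \emph{Proc. Nat. Acad. Sci. U.S.A.}, {\bf 76}(1979), 1550--1553.

\bibitem{DX} Q. Ding and Y. L. Xin, On Chern's problem for rigidity of minimal hypersurfaces in the spheres, \emph{Adv. Math.}, {\bf 227}(2011), 131--145.

\bibitem{F} P. M. N. Feehan, Energy gap for Yang--Mills connections, II: Arbitrary closed Riemannian manifolds, \emph{Adv. Math.}, {\bf 312}(2017), 547--587.

\bibitem{GM} S. Gallot and D. Meyer, Op\'erateur de courbure et laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne, \emph{J. Math. Pures Appl.}, {\bf 54}(1975), 259--284.

\bibitem{GJL} J. Q. Ge, K. Jia and F. G. Li, The sharp first gap for minimal submanifolds in spheres, arXiv:2611.08126.

\bibitem{Ger} C. Gerhardt, An energy gap for Yang--Mills connections, \emph{Comm. Math. Phys.}, {\bf 298}(2010), 515--522.

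\bibitem{GKS} M. Gursky, C. L. Kelleher and J. Streets, A conformally invariant gap theorem in Yang--Mills theory, \emph{Comm. Math. Phys.}, {\bf 361}(2018), 1155--1167.

\bibitem{Lei} L. Lei, Rigidity of minimal submanifolds in spheres of higher codimension, arXiv:2609.04393.

\bibitem{LZ} F. G. Li and Y. H. Zhao, A curvature gap for minimal submanifolds in spheres, arXiv:2608.16095.

\bibitem{MO} M. Min-Oo, An $L_2$-isolation theorem for Yang--Mills fields, \emph{Compositio Math.}, {\bf 47}(1982), 153--163.

\bibitem{O} M. Okumura, Hypersurfaces and a pinching problem on the second fundamental tensor, \emph{Amer. J. Math.}, {\bf 96}(1974), 207--213.

\bibitem{PT} C. K. Peng and C. L. Terng, The scalar curvature of minimal hypersurfaces in spheres, \emph{Math. Ann.}, {\bf 266}(1983), 105--113.

\bibitem{Shen} C. L. Shen, The gap phenomena of Yang--Mills fields over the complete manifold, \emph{Math. Z.}, {\bf 180}(1982), 69--77.

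\bibitem{S} J. Simons, Minimal varieties in Riemannian manifolds, \emph{Ann. of Math.}, {\bf 88}(1968), 62--105.

\bibitem{XX} H. W. Xu and Z. Y. Xu, New result on Chern conjecture for minimal hypersurfaces and its application, arXiv preprint, 2016.

\bibitem{XZ} H. W. Xu and E. T. Zhao, The pinching constant for closed minimal submanifolds of high codimension in the sphere, arXiv:2609.04631.

\end{thebibliography}

\end{document}
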